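\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}

\begin{document}

\title{ON RIGIDITY OF AN ELLIPTIC BILLIARD WITH RATIONAL CAUSTICS NEAR THE BOUNDARY}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Our motivation is Birkhoff's conjecture that ellipses are the only integrable convex billiards. Given any non-circular ellipse and any integer $q_0$, we prove that a sufficiently close table with integrable caustics of rotation numbers $1/q$, $q\ge q_0$, is an ellipse. The question leads to a moment problem for a family that is quadratically close to the exponentials. Every solution of the homogeneous moment problem satisfies a Volterra equation, which continues it into the complex domain and allows us to find it explicitly. As a consequence, every ellipse is locally determined by its unmarked length spectrum.
\end{abstract}

\def\p{\varphi}
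\def\la{\lambda}
\def\om{\omega}
\def\Om{\Omega}
\def\ep{\varepsilon}
\def\M{\mathcal M}
\def\T{\mathcal T}
\def\sn{\operatorname{sn}}
\def\cn{\operatorname{cn}}
\def\dn{\operatorname{dn}}
\def\dist{\operatorname{dist}}

\section{Introduction}
The problem of describing integrable convex billiards goes back to G.D.~Birkhoff and H.~Poritsky \cite{Por}. A caustic is a curve such that a trajectory tangent to it remains tangent after every reflection. Birkhoff's conjecture asserts that if a neighborhood of the boundary is foliated by caustics, then the table is an ellipse. By V.F.~Lazutkin's theorem \cite{Laz}, every smooth table of positive curvature has many caustics with irrational rotation numbers. It is therefore natural to look for rigidity in the rational ones.

We call a caustic with a rational rotation number {\sl integrable} if all trajectories tangent to it are closed. In this paper we assume only that there are integrable caustics with rotation numbers
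\begin{equation}\label{seq}
1/q_0,\quad 1/(q_0+1),\quad 1/(q_0+2),\ \dots,
\end{equation}
where $q_0$ may be arbitrarily large. These caustics form a single sequence converging to the boundary. No foliation is assumed between them.

We briefly review the earlier results. M.~Bialy \cite{Bi} proved that a table whose whole phase cylinder is foliated by non-contractible invariant curves is a disk. M.~Bialy and A.E.~Mironov \cite{BM2} treated centrally symmetric tables foliated up to the rotation number $1/4$. The case of a polynomial first integral is settled in \cite{BM1,Gl}.

The local problem, for tables close to an ellipse, is studied by A.~Avila, J.~De Simoi and V.~Kaloshin \cite{ADK} for small eccentricities, and by V.~Kaloshin and A.~Sorrentino \cite{KS} for all eccentricities. Both papers need the sequence (\ref{seq}) with $q_0=3$, and hence caustics far from the boundary. The reason is a count of conditions. The caustic $1/q$ controls the Fourier modes $\pm q$ of the perturbation, and the modes $0,\pm1,\pm2$ correspond to the five parameters of an ellipse. If $q_0>3$, some modes are left over.

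The papers \cite{HKS,Ko} are the closest to ours. They recover the missing modes from caustics with small rotation numbers $p/q$, $p>1$. G.~Huang, V.~Kaloshin and A.~Sorrentino \cite{HKS} consider small eccentricities and rotation numbers below $1/q_0$. Their result is unconditional for $q_0\le5$. I.~Koval \cite{Ko} admits every $q_0$ and all eccentricities outside a locally finite exceptional set. He also applies this to the Laplace spectrum of almost every ellipse, following the work of H.~Hezari and S.~Zelditch \cite{HZ} on small eccentricities.

Our result goes beyond \cite{HKS,Ko} in two respects. (a) There are no exceptional eccentricities in $(0,1)$. (b) Caustics with $p>1$ are not needed. To our knowledge, rigidity under the sole assumption (\ref{seq}) with arbitrary $q_0$ has not been proved before for any ellipse. We also show that every ellipse is locally determined by the set of lengths of its closed trajectories. The results are local, and the theorem on caustics does not cover perturbations of a circle (see Remark 2).

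The plan of the proof comes from the work of S.A.~Avdonin and B.P.~Belinskiy \cite{AB} on a string with memory. They solve a moment problem for ``quasi-exponentials'' in two stages. Quadratic closeness to the exponentials leaves only a finite-dimensional obstruction. A null relation is then shown to be more regular than was assumed, so that the underlying equation can be applied to it. Here we carry the gain of regularity as far as analytic continuation. The caustic $1/q$ depends analytically on $1/q$, and division of Fourier coefficients by $q$ is integration. Therefore the moment conditions for all large $q$ combine into a single Volterra equation, and the missing conditions contribute only an entire free term.

Several other ideas are borrowed. Deformed Fourier modes close to the exponentials, and the passage from the linear to the nonlinear problem by interpolation, are due to \cite{ADK,KS}. Complex singularities are used for perturbed ellipses in \cite{DR,PR,KS}. The singular points that we meet are the points of isotropic tangency, which are central in \cite{BM1,Gl}.

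Section 2 contains the statements and the necessary facts on the elliptic billiard. The moment problem is derived in Section 3. The main work is done in Section 4, where all solutions of the homogeneous moment problem are found. The two rigidity theorems are proved in Section 5.

\section{Statement of the rigidity problem. The auxiliary elliptic billiard}
\setcounter{equation}{0}
Let $E$ be the ellipse $\gamma(\p)=(a\cos\p,b\sin\p)$, $a\ge b>0$, with exterior unit normal $\mathbf N(\p)$. We denote its eccentricity by $k_0$ and put
$$v(\p)=|\gamma'(\p)|=a\sqrt{1-k_0^2\cos^2\p}.$$
We consider tables $\Om$ bounded by the curves
\begin{equation}\label{graph}
\gamma(\p)+n(\p)\mathbf N(\p),\qquad \p\in\mathbb R/2\pi\mathbb Z .
\end{equation}

{\bf Assumptions.} {\sl 1. $\|n\|_{C^{17}}\le M$. \quad 2. $\|n\|_{C^1}\le\ep_0$.}

Here $M$ is arbitrary and $\ep_0$ will be small. By interpolation, the curvature of $\partial\Om$ is then bounded below by a positive constant.

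By an inscribed $q$-gon, $q\ge3$, we mean the polygon with vertices on $\partial\Om$ given by parameters $\p_0\le\p_1\le\dots\le\p_q=\p_0+2\pi$. Let $L_q(\p_0)$ be the largest perimeter of such a polygon with the given first vertex. We use the condition
$$(C_q)\qquad\qquad L_q\ \hbox{ is constant}.$$

{\bf Remark 1.} {\sl An integrable caustic with rotation number $1/q$ implies $(C_q)$, because trajectories on a non-contractible invariant curve maximize length (see \cite{ADK}). This is the only property of caustics of $\Om$ that we use.}

Below, $K=K(k)$ and $K'=K(k')$ are the complete elliptic integrals, $k'=\sqrt{1-k^2}$, and
$$\theta_k(\p)=\frac{\pi}{2K}\int_0^\p\frac{ds}{\sqrt{1-k^2\cos^2 s}}\,.$$
The following description of the billiard in $E$ is classical (see \cite{CF,PR,KS}).

{\bf Proposition 1.} {\sl (a) If a trajectory meets $E$ at $\gamma(\p)$ at the angle $\alpha$, then $\la=v(\p)\sin\alpha$ is the same at all its reflections.

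(b) Let $0<\la<b$ and $k^2=(a^2-b^2)/(a^2-\la^2)$. Along a positively oriented trajectory, $\theta_k$ increases by $2\pi\om$ from one reflection to the next, where
\begin{equation}\label{rot}
\sn(2K\om,k)=\la/b,\qquad 0<\om<1/2 .
\end{equation}
The map $\la\mapsto\om$ is an increasing bijection of $(0,b)$ onto $(0,1/2)$.}

We write $\la_q,k_q$ for the values corresponding to $\om=1/q$. By (\ref{rot}), $\om$ is an odd holomorphic function of $\la$ near $0$ with nonzero derivative. Hence $\la_q\asymp1/q$, and $k^2=k_0^2+O(\om^2)$ is an even holomorphic function of $\om$ near $0$.

For $0<k<1$, the relation $e^{i\p}=\Phi_k(\theta_k(\p))$ defines the elliptic function
$$\Phi_k(\theta)=\frac{\cn t+ik'\sn t}{\dn t},\qquad t=\frac{2K\theta}{\pi}.$$
We put
$$\sigma_k=\frac{\pi K'}{2K},\qquad r_k=\frac{k}{1+k'},\qquad \Psi_k(y)=\Phi_k(i\sigma_k+y).$$
Note that $r_k+1/r_k=2/k$ and that $r_k$ increases with $k$. Let $D_k$ be the Riemann sphere cut along $[-r_k,r_k]$ and along the image of this segment under $z\mapsto1/z$.

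{\bf Proposition 2.} {\sl (a) $\Phi_k$ maps the cylinder $\{|\Im\theta|<\sigma_k\}/2\pi\mathbb Z$ conformally onto $D_k$, and
\begin{equation}\label{ode}
(\Phi_k')^2=(kK/\pi)^2\,(\Phi_k^2-r_k^2)(\Phi_k^2-r_k^{-2}).
\end{equation}
The values $\pm r_k^{\pm1}$ are taken exactly on $\pi\mathbb Z+i\sigma_k(2\mathbb Z+1)$, each time with multiplicity two.

(b) $\Psi_k$ is even, $\Psi_k(y+\pi)=-\Psi_k(y)$, $\Psi_k(0)=r_k$, and $\Psi_k'<0$ on $(0,\pi)$.

(c) If $a>b$ and $k,\om$ are related as in Proposition 1, then $\Psi_k(\pi\om)=r_{k_0}$.}

Parts (a) and (b) are standard properties of the Jacobi functions \cite[Ch.~XXII]{WW}. In particular, $\Psi_k(y)=k\cn u/(\dn u+k')$ with $u=2Ky/\pi$. To verify (c), we take $\sn u=\la/b$ and compute
$$\frac12\Big(\Psi_k+\frac1{\Psi_k}\Big)=\frac{\dn u}{k\cn u}=\frac{a}{k\sqrt{a^2-\la^2}}=\frac1{k_0}\,.$$

Our main results are as follows.

{\bf Theorem 1.} {\sl Let $E$ be an ellipse other than a circle, $q_0\ge3$, and $M>0$. There exists $\ep_0>0$ such that every table $\Om$ satisfying Assumptions 1 and 2 and the conditions $(C_q)$, $q\ge q_0$, is bounded by an ellipse. In particular, this holds if $\Om$ has integrable caustics with the rotation numbers (\ref{seq}).}

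Let $\mathcal L(\Om)$ be the set of lengths of closed billiard trajectories in $\Om$, without marking or multiplicities.

{\bf Theorem 2.} {\sl Let $E$ be any ellipse and $M>0$. There exists $\ep_0>0$ such that if $\Om$ satisfies Assumptions 1 and 2 and $\mathcal L(\Om)\subset\mathcal L(E)$, then $\partial\Om$ is congruent to $E$.}

\section{Moment problem}
\setcounter{equation}{0}
In Sections 3 and 4 we assume $a>b$. In this section the positive constants $c,C$ are independent of $q$ and $n$, and locally uniform in $(a,b)$.

For a function $\mu$ on $E$ we introduce the moments
\begin{equation}\label{mom}
\M_{m,q}(\mu)=\frac1{2\pi}\int_0^{2\pi}\mu(\p)\,e^{-imq\theta_{k_q}(\p)}\,d\theta_{k_q}(\p),\qquad m\in\mathbb Z\setminus\{0\},\quad q\ge3 .
\end{equation}
We fix $q$, put $\Delta=2\pi/q$, and use $\theta=\theta_{k_q}$ as the coordinate on $E$. The derivative $d\theta/d\p$ is bounded above and below uniformly in $q$.

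{\bf Lemma 1.} {\sl All polygons in $E$ with vertices $\theta_j=\theta_0+j\Delta$ have the same perimeter $\ell_q$. An arbitrary $q$-gon inscribed in $E$ has perimeter at most
$$\ell_q-c\,q^{-2}\delta^2,\qquad \delta=\max_j|\theta_j-\theta_0-j\Delta| .$$}

{\bf Proof}. For $0\le\p'-\p\le2\pi$ we have
\begin{equation}\label{chord}
\gamma(\p')-\gamma(\p)=2\sin\frac{\p'-\p}2\ \gamma'\Big(\frac{\p+\p'}2\Big).
\end{equation}
Thus the length $H$ of the chord satisfies $\partial_\p\partial_{\p'}H=\frac12(v''+v)\sin\frac{\p'-\p}2$, where $v''+v=a^2b^2/v^3$ is taken at $(\p+\p')/2$. In the coordinate $\theta$ this gives
\begin{equation}\label{twist}
\partial_1\partial_2H(\theta,\theta')\ge c\sin\frac{\theta'-\theta}2 .
\end{equation}
By the law of reflection and Proposition 1,
$$\partial_2H(\theta-\Delta,\theta)=-\partial_1H(\theta,\theta+\Delta).$$
Let $u$ be a primitive of this periodic function, and put $W(\theta,\theta')=H(\theta,\theta')-u(\theta')+u(\theta)$. The sums of $W$ and of $H$ over the sides of a polygon differ by a fixed constant. The gradient of $W$ vanishes on the line $\theta'=\theta+\Delta$, so $W$ has a constant value $W_0$ there. This proves the first statement.

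For $0\le y\le2\pi$,
$$W_0-W(\theta,\theta+y)=\int_{\theta+\Delta}^{\theta+y}\int_\theta^{s'-\Delta}\partial_1\partial_2H(s,s')\,ds\,ds' .$$
For either sign of $y-\Delta$, this is the integral of a nonnegative function over a triangle of area $(y-\Delta)^2/2$. On three quarters of the triangle, $s'-s$ lies between $\Delta$ and $(\Delta+y)/2$, and hence in $[\Delta/2,4\pi/3]$. By (\ref{twist}), the integral is at least $cq^{-1}(y-\Delta)^2$. It remains to sum over the sides and to use $\delta^2\le q\sum_j(\theta_{j+1}-\theta_j-\Delta)^2$. $\bullet$

In particular, an ellipse satisfies all the conditions $(C_q)$.

{\bf Lemma 2.} {\sl Let the curve (\ref{graph}) satisfy $(C_q)$, and put $\mu=n/v$, $\ep=\|\mu\|_{C^1}$. Then
\begin{equation}\label{momest}
|\M_{m,q}(\mu)|\le C\min\big(q^4\ep^2,\ \ep/q\big),\qquad m\ne0 .
\end{equation}}

{\bf Proof}. The bound $C\ep/q$ follows by integration by parts.

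When we pass from $E$ to $\partial\Om$, a chord $\mathbf h$ changes by a vector $\mathbf w$ with $|\mathbf w|\le C\ep|\mathbf h|$. Its length changes by $\langle\mathbf h/|\mathbf h|,\mathbf w\rangle+O(\ep^2|\mathbf h|)$. Hence the perimeter of a polygon changes by $P+O(\ep^2)$, where
$$P=\sum_{j=0}^{q-1}n(\p_j)\,\langle\mathbf N(\p_j),\mathbf t_{j-1}-\mathbf t_j\rangle$$
and $\mathbf t_j$ is the direction of the $j$-th side in $E$. By (\ref{chord}), $\mathbf t_j$ is a smooth function of $\p_j+\p_{j+1}$, also for degenerate sides. So each partial derivative of $P$ is $O(\ep)$. At the polygon $\theta_j=\theta_0+j\Delta$, Proposition 1(a) shows that $P$ equals
$$P_q(\theta_0)=2\la_q\sum_{j=0}^{q-1}\mu(\theta_0+j\Delta).$$
At any other polygon with the same first vertex, $|P-P_q(\theta_0)|\le Cq\ep\delta$. Since $Cq\ep\delta-cq^{-2}\delta^2\le C'q^4\ep^2$, Lemma 1 yields
$$L_q(\theta_0)=\ell_q+P_q(\theta_0)+O(q^4\ep^2).$$
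The left side is constant. The Fourier coefficient of $P_q$ with index $mq$ is $2q\la_q\M_{m,q}(\mu)$, and $q\la_q\asymp1$. This proves (\ref{momest}). $\bullet$

We arrive at the homogeneous {\sl moment problem}: find all $\mu\in L^2$ such that
\begin{equation}\label{MP}
\M_{m,q}(\mu)=0,\qquad m\ne0,\quad q\ge q_0 .
\end{equation}
It has the five-dimensional space of solutions
$$\T=\Big\{\frac{p(\p)}{1-k_0^2\cos^2\p}:\ p\ \hbox{ is a trigonometric polynomial of degree}\le2\Big\}.$$
Indeed, let $S$ be a real polynomial of degree at most two on the plane. For small $s$, the ellipse $x_1^2/a^2+x_2^2/b^2-1=sS$ has the form (\ref{graph}) with
$$\mu=\frac{s\,ab\,S(\gamma)}{2v^2}+O(s^2)\quad\hbox{in } C^1 .$$
By Lemma 2, each of its moments is $O(s^2)$. So $S(\gamma)/v^2$ solves (\ref{MP}), and these functions span $\T$.

\section{Completeness property of the quasi-exponentials}
\setcounter{equation}{0}
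The next theorem is the analytic core of the paper.

{\bf Theorem 3.} {\sl Let $0<k_0<1$ and $q_0\ge3$. Then

(a) the space of $L^2$ solutions of (\ref{MP}) is $\T$;

(b) there are a constant $C$ and a finite set $J$ of pairs $(m,q)$, $m\ne0$, $q\ge q_0$, such that for all $\mu\in L^2$,
\begin{equation}\label{lower}
\dist_{L^2}(\mu,\T)^2\le C\sum_{\pm}\sum_{q\ge q_0}|\M_{\pm1,q}(\mu)|^2+C\sum_{(m,q)\in J}|\M_{m,q}(\mu)|^2 .
\end{equation}
The same $C$ and $J$ serve for all eccentricities sufficiently close to $k_0$.}

We use the variable $x=\theta_{k_0}(\p)$ and write $f(x)=\mu(\p)$. The quasi-exponentials are
$$e_q(x)=e^{-iq\theta}\,\frac{d\theta}{dx},\qquad \theta=\theta_{k_{|q|}}(\p),\quad q\in\mathbb Z,\ |q|\ge3,$$
so that $2\pi\M_{\pm1,q}(\mu)=\int_0^{2\pi}f\,e_{\pm q}\,dx$. The proof has two parts.

1) We expand $e_q$ in powers of $1/q$, and obtain quadratic closeness to $\{e^{-iqx}\}$.

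2) We use the whole expansion to continue a solution of (\ref{MP}) analytically, and then determine its singularities.

\subsection{Quadratic closeness}
Put $\sigma=\sigma_{k_0}$, $r=r_{k_0}$, $\Phi=\Phi_{k_0}$, and
$$d(x)=\dist\big(x,\ \pi\mathbb Z+i\sigma(2\mathbb Z+1)\big).$$
We work in the simply connected domain
$$U=\Big\{x\in\mathbb C:\ |\Im x|<\sigma+\tfrac12\min\big(\sigma,\dist(\Re x,\pi\mathbb Z)\big)\Big\}.$$
It contains the closed strip $|\Im x|\le\sigma$, except for the points $\pi\mathbb Z\pm i\sigma$. For $x\in U$, let $\Gamma_x$ be the path from $0$ to $\Re x$ along the real axis and then vertically to $x$. If $0\le\Re x\le2\pi$, then
\begin{equation}\label{path}
d(s)\ge c\,\big(d(x)+|x-s|\big),\qquad s\in\Gamma_x .
\end{equation}
Indeed, $d\ge\sigma$ on the real part of the path. On the vertical part,
$$|x-s|\le\big|\sigma-|\Im s|\big|+\tfrac12\dist(\Re x,\pi\mathbb Z)\le2d(s),$$
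and $d(x)\le d(s)+|x-s|$.

{\bf Lemma 3.} {\sl There are $2\pi$-periodic functions $A_j$, holomorphic in $U$, with
\begin{equation}\label{Aj}
A_0=1,\qquad |A_j(x)|\le C\,(c_0d(x))^{-j},
\end{equation}
such that for real $x$ and all sufficiently large $|q|$,
\begin{equation}\label{exp}
e_q(x)=e^{-iqx}\sum_{j\ge0}A_j(x)\,q^{-j}.
\end{equation}
In particular, $\max_{\mathbb R}|e_q(x)-e^{-iqx}|\le C/|q|$, locally uniformly in $k_0\in(0,1)$.}

{\bf Proof}. Consider
$$g(x)=\frac{\cos^2\p}{1-k_0^2\cos^2\p},\qquad \cos\p=\frac12\Big(\Phi(x)+\frac1{\Phi(x)}\Big).$$
By Proposition 2(a), $g$ is an elliptic function whose only poles are double poles at the zeros of $d$. Thus $|g|\le Cd^{-2}$. For $k=k(\om)$, the coordinate $\theta_k$ is expressed through $x$ by
$$X(x,\om)=\frac{K(k_0)}{K(k)}\int_0^x\big(1-(k^2-k_0^2)g(s)\big)^{-1/2}ds .$$
We integrate along $\Gamma_x$ and recall that $k^2-k_0^2=O(\om^2)$. By (\ref{path}), if $c_0$ is small, this formula defines a holomorphic function for $x\in U$ and complex $|\om|\le c_0d(x)$. It is even in $\om$, and $X-x$ is $2\pi$-periodic in $x$. Also by (\ref{path}),
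$$|X_x-1|\le\frac{C|\om|^2}{d(x)^2}\le C,\qquad |X-x|\le\frac{C|\om|^2}{d(x)}\le C|\om| .$$
Therefore the function
$$A(x,\om)=X_x\,\exp\big(-i(X-x)/\om\big)$$
is holomorphic and bounded on the same set, and $A(x,0)=1$. Let $A_j(x)$ be its Taylor coefficients in $\om$. Cauchy's inequality gives (\ref{Aj}). Since $X$ is even in $\om$, we have $e_q(x)=e^{-iqx}A(x,1/q)$ for both signs of $q$. All constants are locally uniform in $k_0$. $\bullet$

\subsection{Solutions of the homogeneous problem}
From now on we regard $\mu$ as a function of $z=e^{i\p}$, so that $f=\mu\circ\Phi$.

{\bf Lemma 4.} {\sl Let $\mu\in L^2$ and $\M_{\pm1,q}(\mu)=0$ for all $q\ge q_0$. Then $\mu$ extends holomorphically to $D_{k_0}$. It can be continued across every interior point of the cuts, from either side. Near the end points $\pm r^{\pm1}$ it grows at most like a negative power of the distance to them.}

{\bf Proof}. {\bf Step A (The Volterra equation).} Put $R=1/(c_0\sigma)$, so that $|A_j|\le CR^j$ on the real axis. Fix an integer $Q>\max(R,q_0)$ such that (\ref{exp}) holds for $|q|\ge Q$. In terms of Fourier coefficients, the hypothesis gives
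$$\sum_{j\ge0}q^{-j}\,\widehat{A_jf}(q)=0,\qquad |q|\ge Q .$$
Hence $\sum_{j\ge0}y_j=0$ in $L^2(0,2\pi)$, where
$$y_j(x)=\sum_{|q|\ge Q}q^{-j}\,\widehat{A_jf}(q)\,e^{iqx},\qquad \|y_j\|_{L^2}\le C(R/Q)^j .$$
Here and in the rest of the proof, the constants may depend on $f$ and $Q$.

Let $w_j$ be the part of the Fourier series of $A_jf$ with $|q|<Q$. Then $y_0=f-w_0$ and $y_j^{(j)}=i^j(A_jf-w_j)$. For $j\ge1$, Taylor's formula reads
\begin{equation}\label{taylor}
y_j(x)=p_j(x)+i^j\int_0^x\frac{(x-s)^{j-1}}{(j-1)!}\,(A_jf-w_j)(s)\,ds,
\end{equation}
where $p_j(x)=\sum_{l<j}y_j^{(l)}(0)x^l/l!$. By the Cauchy--Schwarz inequality, $|y_j^{(l)}(0)|\le CR^jQ^{l-j}$ for $l<j$. So for all complex $x$,
$$|p_j(x)|\le C(R/Q)^je^{Q|x|},\qquad |w_j(x)|\le CR^je^{Q|x|}.$$
We sum (\ref{taylor}) over $j$. The terms containing $p_j$ and $w_j$ converge locally uniformly in $\mathbb C$. We obtain, for almost all real $x$,
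\begin{equation}\label{volt}
f(x)+\int_0^xB(x,s)f(s)\,ds=h(x),
\end{equation}
where $h$ is an entire function and
$$B(x,s)=\sum_{j\ge1}i^jA_j(s)\,\frac{(x-s)^{j-1}}{(j-1)!}\,.$$

{\bf Step B (Continuation).} By (\ref{Aj}), the kernel is holomorphic in $U\times U$, and
\begin{equation}\label{Best}
|B(x,s)|\le\frac{C}{d(s)}\,\exp\frac{|x-s|}{c_0d(s)}\,.
\end{equation}
We solve (\ref{volt}) in $U$ by iterations. The iterates are holomorphic because $U$ is simply connected. Integrating along $\Gamma_x$, we bound the $l$-th term of the iteration series on a compact set by $C^{l+1}/l!$. So there is a holomorphic solution in $U$. By uniqueness for Volterra equations, it coincides with $f$ on the real axis, and hence it is $2\pi$-periodic.

For $0\le\Re x\le2\pi$, the estimates (\ref{path}) and (\ref{Best}) give
$$|f(x)|\le C+C\int_{\Gamma_x}\frac{|f(s)|}{d(s)}\,|ds| .$$
Initial parts of $\Gamma_x$ are paths of the same kind, so the Gronwall inequality applies. Using (\ref{path}) once more, we find
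$$|f(x)|\le C\exp\Big(C\int_{\Gamma_x}\frac{|ds|}{d(s)}\Big)\le C'd(x)^{-C'} .$$

We return to $z=\Phi(x)$. By Proposition 2, $\Phi$ is locally biholomorphic at the points of the lines $\Im x=\pm\sigma$ that belong to $U$. Near the remaining points of these lines, the distance from $\Phi(x)$ to the end of the cut is comparable to $d(x)^2$. All statements follow. $\bullet$

So far only the moments with $m=\pm1$ have been used. We need the other moments for just two values of $q$.

{\bf Lemma 5.} {\sl Every $L^2$ solution $\mu$ of (\ref{MP}) is a rational function of $z$. Its only possible poles on the Riemann sphere are simple poles at $\pm r^{\pm1}$.}

{\bf Proof}. {\bf Step A (A local functional equation).} Take an {\sl odd} $q\ge q_0$, and write $\Psi=\Psi_{k_q}$, $\rho=r_{k_q}$. We have $r<\rho<1$, so $D_{k_q}\subset D_{k_0}$. The equalities $\M_{m,q}(\mu)=0$, $m\ne0$, mean that $\sum_j\mu(\Phi_{k_q}(\theta+2\pi j/q))$ is constant for real $\theta$. By Lemma 4, this remains true for $|\Im\theta|<\sigma_{k_q}$. Thus
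\begin{equation}\label{orbit}
\sum_{j\bmod q}\mu\Big(\Psi\Big(\frac{(2j+1)\pi}q+\alpha\Big)\Big)={\rm const}
\end{equation}
for small $\alpha$ with $\Im\alpha<0$.

By Proposition 2(b),(c), on the real axis $\Psi$ takes the value $r$ only at $\pm\pi/q$, and the value $-r$ only at $(q\pm1)\pi/q$, modulo $2\pi$. The latter points are even multiples of $\pi/q$, so they do not occur in (\ref{orbit}) at $\alpha=0$. For $j\ne0,-1$ there are therefore two possibilities.

If $(2j+1)\pi/q\equiv\pi$, then the argument of $\mu$ is close to $-\rho$, where $\mu$ is holomorphic. Otherwise it is close to an interior point of $[-r,r]$. It then stays on one side of the cut, because $\Psi$ is real on the real axis and $\Psi'\ne0$ at this point. In both cases Lemma 4 shows that the term extends holomorphically to a neighborhood of $\alpha=0$.

Put $F(\alpha)=\mu(\Psi(\pi/q+\alpha))$. This function is holomorphic in a small disk cut along $\alpha\ge0$. Since $\Psi$ is even, the terms with $j=0$ and $j=-1$ are $F(\alpha)$ and $F(-\alpha)$. We conclude that
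\begin{equation}\label{FG}
F(\alpha)+F(-\alpha)=G(\alpha),\qquad \Im\alpha<0,
\end{equation}
where $G$ is holomorphic in a full neighborhood of $0$.

{\bf Step B (Two involutions).} The formula
$$\iota_q:\ \Psi(\pi/q+\alpha)\mapsto\Psi(\pi/q-\alpha)$$
defines a holomorphic involution near $z=r$. By Taylor's formula and (\ref{ode}),
$$\iota_q(r+w)=r-w+\beta_qw^2+O(w^3),$$
$$\beta_q=\frac{\Psi''(\pi/q)}{\Psi'(\pi/q)^2}=\frac{r}{r^2-\rho^2}+\frac{r}{r^2-\rho^{-2}}\,.$$
As $q\to\infty$, $\rho$ decreases to $r$, and so $\beta_q\to-\infty$. We choose odd $q,q'\ge q_0$ with $\beta=\beta_q-\beta_{q'}\ne0$. Then $\tau=\iota_q\circ\iota_{q'}$ has the form
$$\tau(r+w)=r+w+\beta w^2+O(w^3).$$
Consequently, if a meromorphic germ $u$ at $r$ has the leading term $u_lw^l$ with $l\ne0$, then
\begin{equation}\label{lead}
u\circ\tau-u\quad\hbox{has the leading term}\quad l\beta u_lw^{l+1}.
\end{equation}

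{\bf Step C (The jump vanishes).} Let $\nu$ be the difference of the two boundary values of $\mu$ on $(-r,r)$. It is real-analytic there by Lemma 4. For small $\alpha>0$, we pass to the limit in (\ref{FG}) at the points $\alpha$ and $-\alpha$:
$$F(\alpha-i0)+F(-\alpha)=G(\alpha),\qquad F(-\alpha)+F(\alpha+i0)=G(-\alpha).$$
Hence
$$F(\alpha-i0)-F(\alpha+i0)=G(\alpha)-G(-\alpha).$$
The right side is holomorphic at $0$ and odd. So $\nu$ extends holomorphically to a neighborhood of $r$, with $\nu(r)=0$ and $\nu\circ\iota_q=-\nu$. The same is true for $q'$, and therefore $\nu\circ\tau=\nu$. By (\ref{lead}), $\nu$ vanishes near $r$, and then on all of $(-r,r)$.

{\bf Step D (The pole is simple).} Now $\mu$ is holomorphic across $(-r,r)$, and $r$ is an isolated singular point. By the growth estimate of Lemma 4, it is at most a pole. By (\ref{FG}), the functions $\mu+\mu\circ\iota_q$ and $\mu+\mu\circ\iota_{q'}$ are holomorphic at $r$. Hence so is
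$$\mu\circ\tau-\mu=(\mu+\mu\circ\iota_q)\circ\iota_{q'}-(\mu+\mu\circ\iota_{q'}).$$
By (\ref{lead}), the order of the pole is at most one.

The substitutions $z\mapsto-z$ and $z\mapsto1/z$ act on every $\theta_k$ as $\theta\mapsto\theta+\pi$ and $\theta\mapsto-\theta$. They preserve (\ref{MP}). So the same conclusions hold for the second cut and for the other three end points. $\bullet$

{\bf Proof of Theorem 3}. By Lemma 5, a solution of (\ref{MP}) is a polynomial in $z$ of degree at most four divided by
$$(z^2-r^2)(z^2-r^{-2})=-4k_0^{-2}z^2(1-k_0^2\cos^2\p).$$
Thus it belongs to $\T$. The converse was shown in Section 3. This proves (a).

Consider the operator $f\mapsto\{\M_{\pm1,q}(\mu)\}_{q\ge q_0}$ from $L^2(0,2\pi)$ to $\ell^2$. By Lemma 3, it differs from $f\mapsto\{\hat f(\pm q)\}_{q\ge q_0}$ by a Hilbert--Schmidt operator. So its range is closed and its kernel is finite-dimensional. By (a), finitely many further moments, $(m,q)\in J$, reduce the kernel to $\T$. Let $\mathcal R$ be the operator with these moments added, and let $\Pi$ be the orthogonal projection onto $\T$ in $L^2(dx)$. Then
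\begin{equation}\label{RP}
\|f\|\le C\big(\|\mathcal Rf\|+\|\Pi f\|\big).
\end{equation}
Each moment, as a functional of $f$, depends continuously on $k_0$. The uniform bound $C/|q|$ in Lemma 3 then shows that $\mathcal R$ is norm-continuous in $k_0$. The same is true for $\Pi$. Hence (\ref{RP}), with $2C$ in place of $C$, holds for all nearby eccentricities. We apply it to $f-\Pi f$ and use $\mathcal R\Pi=0$ to obtain (b). $\bullet$

{\bf Remark 2.} {\sl For a circle, Theorem 3 is false if $q_0>3$, since $e^{il\p}$ solves (\ref{MP}) for all $|l|<q_0$. The circle would require an analysis of higher order terms, which we do not carry out.}

\section{Rigidity. Length spectrum}
\setcounter{equation}{0}
We first apply Theorem 3 to the nonlinear problem.

{\bf Proof of Theorem 1}. Let $E'$ be the conic through the five points of $\partial\Om$ with $\p=2\pi j/5$. For small $\ep_0$, it is a non-circular ellipse whose center and axes differ from those of $E$ by $O(\ep_0)$. In normal coordinates about $E'$, the curve $\partial\Om$ again has the form (\ref{graph}). From now on, $n$, $\mu$, $\T$ and the moments refer to $E'$. We have
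$$\ep=\|\mu\|_{C^1}\le C\ep_0,\qquad \|\mu\|_{C^{17}}\le C,$$
with constants depending only on $E$, $q_0$ and $M$. Moreover, $\mu$ vanishes at five points $2\pi j/5+O(\ep_0)$.

Suppose that $\ep>0$. We use the first bound in (\ref{momest}) for $q\le\ep^{-1/5}$ and for $(m,q)\in J$, and the second bound for $q>\ep^{-1/5}$. The right side of (\ref{lower}) is then at most $C\ep^{11/5}$. Hence the orthogonal decomposition $\mu=\mu_0+\mu_1$, $\mu_0\in\T$, satisfies
$$\|\mu_1\|_{L^2}\le C\ep^{11/10},\qquad \|\mu_1\|_{H^{17}}\le C .$$
The Gagliardo--Nirenberg inequality gives
$$\|\mu_1\|_{C^1}\le C\|\mu_1\|_{L^2}^{31/34}\|\mu_1\|_{H^{17}}^{3/34}\le C\ep^{341/340}.$$
At the five zeros of $\mu$ we have $\mu_0=-\mu_1$. A trigonometric polynomial of degree two is controlled by its values at five separated points. So $\|\mu_0\|_{C^1}\le C\ep^{341/340}$ as well, and
$$\ep\le C\ep^{341/340}.$$
This is impossible if $\ep_0$ is small. Thus $\mu=0$ and $\partial\Om=E'$. $\bullet$

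We turn to the length spectrum. The next lemma is an elementary uniform version of known facts: the asymptotics of S.~Marvizi and R.~Melrose \cite{MM} and J.~Mather's minimax criterion \cite{Ma}. Let $\ell_\Om$ be the perimeter of $\Om$, $\kappa$ the curvature of its boundary, and
$$c_\Om=\frac1{24}\Big(\int_{\partial\Om}\kappa^{2/3}ds\Big)^3,\qquad T_q=\max L_q .$$

{\bf Lemma 6.} {\sl Let $E$ be any ellipse, and let Assumptions 1 and 2 hold with small $\ep_0$. There are $C_1$ and $q_1$, depending only on $E$ and $M$, such that for $q\ge q_1$ the interval
$$I_q=\big\{t:\ |t-\ell_\Om+c_\Om q^{-2}|\le C_1q^{-4}\big\}$$
contains $T_q$, and $T_q\in\mathcal L(\Om)$. If $I_q$ contains no other point of $\mathcal L(\Om)$, then $(C_q)$ holds.}

{\bf Proof}. We parametrize $\partial\Om$ by $\xi\in\mathbb R/\mathbb Z$, with $d\xi$ proportional to $\kappa^{2/3}ds$. An arc of length $s$ is longer than its chord by $\kappa^2s^3/24+O(s^5)$, where $\kappa$ is taken at the midpoint. Therefore, for an arc of $\xi$-length $y\in[0,1]$, this excess $D$ satisfies
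$$|D-c_\Om y^3|\le C_1y^5,\qquad D\ge cy^3,$$
uniformly in $\Om$. In particular, every $q$-gon that is equally spaced in $\xi$ has its perimeter in $I_q$.

Choose $y_0>0$, independent of $\Om$, so that $c_\Om y^3-C_1y^5$ is convex on $[0,y_0]$. If all arcs of a $q$-gon have $y\le y_0$, Jensen's inequality shows that its perimeter is at most $\max I_q$. Otherwise its perimeter is at most $\ell_\Om-cy_0^3$, which is smaller still for large $q$. Hence $T_q\in I_q$.

Let $\Sigma$ be the compact set of inscribed $q$-gons, with a marked first vertex, whose perimeter is at least $\min I_q$. For large $q$ we have $\max I_{q-1}<\min I_q$, so no polygon in $\Sigma$ has coinciding vertices. The perimeter is thus smooth near $\Sigma$, and its critical points in $\Sigma$ are closed trajectories with lengths in $I_q$. In particular, $T_q\in\mathcal L(\Om)$.

Suppose that $T_q$ is the only critical value in $I_q$, and let $\eta>0$. The ascending gradient flow preserves $\Sigma$. In finite time it carries $\Sigma$ into the set where the perimeter exceeds $T_q-\eta$. The equally spaced polygons form a loop in $\Sigma$ along which the first vertex goes once around $\partial\Om$. The deformed loop has the same degree, so its first vertex takes every position. Hence $L_q\ge T_q-\eta$ everywhere, and $(C_q)$ follows. $\bullet$

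{\bf Proof of Theorem 2}. Let $\ell$ be the perimeter of $E$. We first show that $\mathcal L(E)\cap[0,3\ell/2)$ consists of the numbers
\begin{equation}\label{lq}
\ell_q=\ell-c_Eq^{-2}+O(q^{-4}),\qquad q\ge3,
\end{equation}
and of finitely many other points. The asymptotics (\ref{lq}) is Lemma 6 applied to $E$.

Fix a small $\la_*>0$. On a trajectory with $\la<\la_*$, each chord is at least $3/4$ of the arc it subtends. If such a trajectory is closed and shorter than $3\ell/2$, then it goes around $E$ once, and its length is some $\ell_q$. If $\la\ge\la_*$, the chords are bounded below, so a trajectory shorter than $3\ell/2$ has a bounded number of reflections. For a fixed number of vertices, the perimeter is a smooth semialgebraic function on the set of polygons with distinct consecutive vertices. By the semialgebraic Sard theorem \cite[Ch.~9]{BCR}, it has finitely many critical values. This proves the claim.

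The numbers $T_q<\ell_\Om$ belong to $\mathcal L(E)$ and converge to $\ell_\Om$, which is close to $\ell$. Hence $\ell_\Om=\ell$. Also, $c_\Om$ is close to $c_E$. By (\ref{lq}), at a distance of order $q^{-2}$ below $\ell$, the points of $\mathcal L(E)$ are at least $cq^{-3}$ apart for large $q$. The length of $I_q$ is $2C_1q^{-4}$. So there is $q_0$, depending only on $E$ and $M$, such that $I_q$ contains just one point of $\mathcal L(\Om)$ for $q\ge q_0$. By Lemma 6, $\Om$ satisfies $(C_q)$ for all $q\ge q_0$.

Suppose that $E$ is not a circle. By Theorem 1, $\partial\Om$ is an ellipse, with semi-axes $a',b'$ close to $a,b$. The trajectory along its major axis gives $4a'\in\mathcal L(E)$. Since $4a<\ell$, the point $4a$ is isolated in $\mathcal L(E)$, and so $a'=a$. The perimeters are equal, hence $b'=b$.

Finally, let $E$ be a circle. For large $q$ we have $T_q=\ell_{q'}$ with an integer
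$$q'=q\sqrt{c_E/c_\Om}+O(1/q).$$
Taking differences of consecutive terms, we see that $\sqrt{c_E/c_\Om}$ is an integer. It is close to $1$, so $c_\Om=c_E$. This is the case of equality in H\"older's inequality
$$\int_{\partial\Om}\kappa^{2/3}ds\le(2\pi)^{2/3}\ell^{1/3}.$$
Therefore $\kappa$ is constant, and $\partial\Om$ is a circle of perimeter $\ell$. $\bullet$

\begin{thebibliography}{99}

\bibitem{AB} S.A. Avdonin and B.P. Belinskiy, {\it On controllability of a non-homogeneous elastic string with memory}, arXiv:1110.6070.

\bibitem{ADK} A. Avila, J. De Simoi, and V. Kaloshin, {\it An integrable deformation of an ellipse of small eccentricity is an ellipse}, Ann. of Math., 184 (2016).

\bibitem{Bi} M. Bialy, {\it Convex billiards and a theorem by E. Hopf}, Math. Z., 214 (1993).

\bibitem{BM1} M. Bialy and A.E. Mironov, {\it Angular billiard and algebraic Birkhoff conjecture}, Adv. Math., 313 (2017).

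\bibitem{BM2} M. Bialy and A.E. Mironov, {\it The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables}, Ann. of Math., 196 (2022).

\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy, {\it Real Algebraic Geometry}, Springer, 1998.

\bibitem{CF} S.-J. Chang and R. Friedberg, {\it Elliptical billiards and Poncelet's theorem}, J. Math. Phys., 29 (1988).

\bibitem{DR} A. Delshams and R. Ram\'{\i}rez-Ros, {\it Poincar\'e--Melnikov--Arnold method for analytic planar maps}, Nonlinearity, 9 (1996).

\bibitem{Gl} A. Glutsyuk, {\it On polynomially integrable Birkhoff billiards on surfaces of constant curvature}, J. Eur. Math. Soc., 23 (2021).

\bibitem{HZ} H. Hezari and S. Zelditch, {\it One can hear the shape of ellipses of small eccentricity}, Ann. of Math., 196 (2022).

\bibitem{HKS} G. Huang, V. Kaloshin, and A. Sorrentino, {\it Nearly circular domains which are integrable close to the boundary are ellipses}, Geom. Funct. Anal., 28 (2018).

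\bibitem{KS} V. Kaloshin and A. Sorrentino, {\it On the local Birkhoff conjecture for convex billiards}, Ann. of Math., 188 (2018).

\bibitem{Ko} I. Koval, {\it Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse}, arXiv:2111.12171.

\bibitem{Laz} V.F. Lazutkin, {\it The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv., 7 (1973).

\bibitem{MM} S. Marvizi and R. Melrose, {\it Spectral invariants of convex planar regions}, J. Differential Geom., 17 (1982).

\bibitem{Ma} J.N. Mather, {\it A criterion for the non-existence of invariant circles}, Publ. Math. IH\'ES, 63 (1986).

\bibitem{PR} S. Pinto-de-Carvalho and R. Ram\'{\i}rez-Ros, {\it Non-persistence of resonant caustics in perturbed elliptic billiards}, Ergodic Theory Dynam. Systems, 33 (2013).

\bibitem{Por} H. Poritsky, {\it The billiard ball problem on a table with a convex boundary---an illustrative dynamical problem}, Ann. of Math., 51 (1950).

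\bibitem{WW} E.T. Whittaker and G.N. Watson, {\it A Course of Modern Analysis}, 4th ed., Cambridge University Press, 1927.

\end{thebibliography}

\end{document}
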